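\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{defn*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\eps}{\varepsilon}

\title{Sharp gaps of scl for groups acting on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Heuer proved that hyperbolic elements of a group acting on a tree have stable commutator length at least $1/2-1/n$ if the edge stabilizers are $n$-relatively torsion-free. We prove the same bound, with no error term, for elements of large translation length in a group acting on any Gromov hyperbolic space, under a coarse form of their hypothesis. Their bound follows by rescaling, and it extends to $\R$-trees.

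For hyperbolic groups the hypothesis is also necessary. This determines the first accumulation point of scl in every non-elementary hyperbolic group. In the torsion-free case it was known to lie in $[1/12,1/2]$. Its least value is $1/6$ among torsion-free hyperbolic groups, and $3/10$ among closed orientable hyperbolic $3$-manifolds.

The proof cuts a surface along long thin bands and compares the Euler characteristic of each remaining piece with a winding number.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{commutator length} $\cl_G(g)$ of an element $g\in[G,G]$ is the least number of commutators with product $g$. Its \emph{stable commutator length} is
$$\scl_G(g)=\lim_{m\to\infty}\frac{\cl_G(g^m)}{m}.$$
This extends by homogeneity to elements with a power in $[G,G]$, and it is $\infty$ on all others. We refer to \cite{Cal09} for background.

Sharp lower bounds for scl have mostly come from trees. They were found for free groups by Duncan--Howie \cite{DH}, for free products by Chen \cite{Che18} and Ivanov--Klyachko \cite{IK}, and for certain amalgams by Heuer \cite{Heu}. A theorem of Chen--Heuer \cite{CH} contains these bounds. They call a subgroup $H\le G$ \emph{$n$-relatively torsion-free} ($n$-RTF) if
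$$af_1\cdots af_k\neq 1\qquad\text{for all } a\in G\setminus H,\quad f_i\in H,\quad 1\le k<n.$$
Their theorem says that if $G$ acts on a tree and edge stabilizers are $n$-RTF in the adjacent vertex stabilizers, then $\scl_G(g)\ge 1/2-1/n$ for every hyperbolic element $g$.

Much less was known for other hyperbolic spaces. For long elements in closed hyperbolic manifolds and in torsion-free hyperbolic groups, the best constant we are aware of is the $1/12$ of Calegari \cite{Cal08} and Calegari--Fujiwara \cite{CF}.

In this article we extend the Chen--Heuer bound to isometric actions on all geodesic hyperbolic spaces $X$. Write $|g|=\inf_x d(x,gx)$ for the translation length and $(y|z)_x$ for the Gromov product.

\begin{defn*}
An \emph{$\eps$-pinwheel of order $k\ge2$} consists of points $x,y,z\in X$ and elements $h_1,\dots,h_k\in G$ such that
$$h_1\cdots h_k=1,\qquad (y|z)_x\le\eps,\qquad d(h_ix,x)\le\eps,\qquad d(h_iy,z)\le\eps\quad\text{for all }i.$$
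Its \emph{center} is $x$ and its \emph{radius} is $d(x,y)$. The action is \emph{coarsely $n$-RTF}, with \emph{gauge} $R\colon(0,\infty)\to(0,\infty)$, if for each $\eps>0$ all $\eps$-pinwheels of order less than $n$ have radius at most $R(\eps)$.
\end{defn*}

Thus each $h_i$ turns one half of a nearly straight path onto the other half, as a rotation of order $k$ in a tree would.

\begin{theorem}[Theorem \ref{thm:main}]\label{A}
Given $3\le n<\infty$, $\delta>0$ and $R$, there is a constant $L_0$ with the following property. If an action of $G$ on a geodesic $\delta$-hyperbolic space is coarsely $n$-RTF with gauge $R$, then
$$\scl_G(g)\ge\frac12-\frac1n\qquad\text{whenever } |g|\ge L_0.$$
\end{theorem}

For trees the hypothesis of Chen--Heuer implies ours, and rescaling the metric removes $L_0$. This recovers their bound and proves it for $\R$-trees (Corollary \ref{cor:tree}). Every acylindrical action of a group without involutions is coarsely $3$-RTF, so its long elements have $\scl\ge1/6$ (Lemma \ref{lem:acyl}). For such actions on trees, compare the constant $1/24$ in \cite[Theorem 6.11]{CFL}. In general $L_0$ cannot be removed, since short geodesics in hyperbolic $3$-manifolds can have arbitrarily small scl \cite{Cal08}.

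\subsection{Hyperbolic groups}
The \emph{first accumulation point} $\delta_\infty(G)$ is the supremum of all $t$ such that only finitely many conjugacy classes have $\scl<t$. Calegari--Fujiwara \cite[Theorem B]{CF} proved $1/12\le\delta_\infty(G)\le1/2$ for non-elementary torsion-free hyperbolic groups. We compute this number.

For a hyperbolic group $G$, let $n(G)\in\{2,3,\dots,\infty\}$ be the largest $n$ such that the stabilizer of every point of $\partial G$ is $n$-RTF. If $G$ is torsion-free, these stabilizers are trivial or maximal cyclic. Then $n(G)$ is the least $k\ge1$ for which a relation
\begin{equation}\label{eq:rel}
ac^{j_1}ac^{j_2}\cdots ac^{j_k}=1
\end{equation}
holds between two non-commuting elements $a,c$.

\begin{theorem}[Section \ref{sec:first}]\label{B}
Every non-elementary hyperbolic group satisfies
$$\delta_\infty(G)=\frac12-\frac1{n(G)}.$$
If $n(G)<\infty$, then finitely many conjugacy classes have scl below this value and infinitely many have scl equal to it. If $G$ is torsion-free then $\delta_\infty(G)\ge1/6$, and equality occurs.
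\end{theorem}

The tree theorem also holds for $n=\infty$. So one might expect that when $n(G)=\infty$, only finitely many classes have $\scl<1/2$. This is false, and in particular $L_0$ cannot be made independent of $n$ for a fixed action.

\begin{theorem}[Section \ref{sec:infty}]\label{C}
There is a torsion-free hyperbolic group with $n(G)=\infty$ in which infinitely many conjugacy classes have $\scl<1/2$.
\end{theorem}

The torsion-free examples in this paper realize $n(G)=3,5,\infty$. We do not know whether every $n\ge3$ occurs.

\subsection{$3$-manifold groups}
Write $\scl_{(M,\partial M)}$ for scl in $\pi_1M$ relative to the peripheral subgroups.

\begin{theorem}[Section \ref{sec:3mfd}]\label{D}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume. Let $Y$ be a closed orientable prime $3$-manifold whose geometric decomposition has only hyperbolic pieces.
\begin{enumerate}
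\item Every peripheral subgroup of $\pi_1M$ is $5$-RTF.
\item All but finitely many closed geodesics of $M$ have $\scl_{(M,\partial M)}\ge3/10$.
\item All but finitely many conjugacy classes of $\pi_1Y$ have $\scl\ge3/10$.
\end{enumerate}
The constants $5$ and $3/10$ are optimal.
\end{theorem}

In \cite[Section 6]{CH}, part (1) is proved with $3$ in place of $5$, and the authors ask whether any larger number works. They obtain (2) with any constant below $1/24$, and (3) with $1/48$.

\subsection{Method}
We estimate admissible surfaces directly and do not construct quasimorphisms. As in \cite{Cal08,CF}, most of the boundary of such a surface runs along thin bands. We prove this for arbitrary actions by cutting along short arcs, in the spirit of Olshanskii \cite{Ols89,Ols93}.

Each piece left between the bands has a winding number, which records how its corners are placed around the loop representing $g$. This is a continuous version of the cost assignments in \cite{Che18,CH}. Winding numbers are integers, so the errors of coarse geometry do not affect the final bound. Only one kind of piece is too efficient: a disk with fewer than $n$ corners and winding number zero. Such a disk gives a pinwheel. Hence one of its bands is short, and we can remove that band.

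\subsection*{Organization of the paper}
Section \ref{sec:back} collects background. Section \ref{sec:main} proves Theorem \ref{A} and checks its hypothesis for trees and for acylindrical actions. Section \ref{sec:hyp} treats hyperbolic groups and Section \ref{sec:3mfd} treats $3$-manifolds.

\section{Background}\label{sec:back}

\subsection{Relative stable commutator length}
Let $\Hc$ be a family of subgroups of $G$. A \emph{relative admissible surface} for $g$ of degree $N>0$ is a compact oriented surface $S$ mapped to a $K(G,1)$, with boundary circles of two kinds. A \emph{$g$-circle} represents a positive power of $g$, and these exponents sum to $N$. An \emph{extra circle} represents an element of a member of $\Hc$. Let $\chi^-$ denote the Euler characteristic with disks and spheres discarded. Then
$$\scl_{(G,\Hc)}(g)=\inf_S\frac{-\chi^-(S)}{2N};$$
see \cite[Proposition 2.13]{Cal09} and \cite[Proposition 2.9]{Che20}. This is at most $\scl_G(g)$, with equality if $\Hc$ is empty.

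Our upper bounds come from the following lemma. Part (2) is \cite[Theorem 2.4]{IMT}.

\begin{lemma}\label{lem:gt}
\leavevmode
\begin{enumerate}
\item If each $u_iv_i^{-1}$ is conjugate to $g$, then $(u_1\cdots u_k)(v_1\cdots v_k)^{-1}$ is a product of $k$ conjugates of $g$.
\item If a product of $k\ge2$ conjugates of $g$ is trivial, then $\scl_G(g)\le1/2-1/k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), induct using $(uU)(vV)^{-1}=u(UV^{-1})u^{-1}\cdot uv^{-1}$. In (2), a sphere with $k$ holes is admissible of degree $k$.
\end{proof}

\subsection{Relatively torsion-free subgroups}\label{sec:rtf}
We use three facts from \cite[Section 3]{CH}. The $n$-RTF property is transitive. A normal subgroup with torsion-free quotient is $\infty$-RTF. In a graph of groups whose edge groups are $n$-RTF in the adjacent vertex groups, the vertex groups are $n$-RTF in the whole group. In particular, free factors of free groups are $\infty$-RTF.

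\subsection{Polygons in hyperbolic spaces}
A geodesic space is \emph{$\delta$-hyperbolic} if, in every geodesic triangle, points with the same image in the comparison tripod are at distance at most $\delta$. In this subsection $\delta=1$.

\begin{lemma}\label{lem:quad}
Let $\sigma,\sigma'\colon[0,l]\to X$ be geodesics whose corresponding endpoints are within $\omega$. Then there is $c$ with $|c|\le\omega$ such that $d(\sigma(t),\sigma'(t+c))\le2$ for all $t\in[\omega,l-2\omega]$.
\end{lemma}
\begin{proof}
Let $\tau$ be a geodesic from $\sigma(0)$ to $\sigma'(l)$. Its length is $l-c$ with $|c|\le\omega$. The two triangles on $\tau$ show that $\tau(t)$ is within $1$ of $\sigma(t)$ for $t\le l-c-\omega$, and within $1$ of $\sigma'(t+c)$ for $t\ge\omega$.
\end{proof}

Regard a geodesic polygon as a map from an oriented circle, parametrized by arc length. A \emph{strip} is a pair of intervals of equal length in this circle, each contained in a side. The orientation-reversing isometry between them matches their points. The \emph{width} of the strip is the largest distance in $X$ between matched points. The next lemma is close to the polygon lemmas of \cite{Ols93}. What matters is that its bounds are linear in the number of sides.

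\begin{lemma}\label{lem:polygon}
A geodesic polygon with $q$ sides has at most $2q$ strips of width at most $2$, whose intervals have pairwise disjoint interiors and cover the perimeter except for length at most $144q$.
\end{lemma}
\begin{proof}
The case $q\le2$ is clear. For $q\ge3$, replace $m=\lfloor q/2\rfloor\ge q/3$ disjoint pairs of consecutive sides by geodesic diagonals. Apply induction to the resulting polygon, which has $q'=q-m$ sides.

Consider one of the $m$ triangles cut off. The tripod leg at its outer vertex gives a strip of width at most $1$. Its diagonal splits at one point into two intervals. These are matched isometrically with the rest of the two outer sides, preserving orientation and moving points by at most $1$.

Subdivide the strips of the smaller polygon at these $m$ points, which gives at most $2q'+m$ strips. Transfer them to the original polygon, where they have width at most $4$. By Lemma \ref{lem:quad} we can restore width $2$ in each strip, losing length at most $24$. In total there are at most $2q'+2m=2q$ strips. The uncovered length is at most $144q'+24(2q'+m)\le144q'+48q\le144q$.
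\end{proof}

\section{Scl of long elements}\label{sec:main}

Until the end of Subsection \ref{sec:bound}, fix a coarsely $n$-RTF action with $3\le n<\infty$. Fix also a family $\Hc$ of subgroups all of whose elements have translation length $0$. We rescale so that $\delta=1$, and we may take $R$ nondecreasing.

\subsection{Surfaces and bands}
Fix $g\in G$ and a point $o$ with $L:=d(o,go)\le|g|+1$. We assume throughout that $L$ exceeds a constant depending only on $n$ and $R$.

Let $\gamma\colon\R\to X$ be a geodesic from $o$ to $go$ on $[0,L]$, extended by $\gamma(t+L)=g\gamma(t)$. Since $d(\gamma(s),\gamma(s+L))\ge L-1$ for all $s$, we have
\begin{equation}\label{eq:local}
|s-t|-1\le d(\gamma(s),\gamma(t))\le|s-t|\qquad\text{if }|s-t|\le L.
\end{equation}
By the local-to-global principle, $\gamma$ is a quasi-geodesic with universal constants. Together with stability of quasi-geodesics \cite[Chapter 3]{CDP}, this gives a universal constant $D\ge2$ with two properties.
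\begin{enumerate}
\item[(a)] If $d(\gamma(s),\gamma(t))\le2$ then $|s-t|\le D$.
\item[(b)] Take two subpaths of translates of $\gamma$, each run in either direction, whose corresponding endpoints are within $2$. Then they can be traversed continuously and monotonically while staying within $D$ of each other.
\end{enumerate}
For (b), project widely spaced points of each subpath to a geodesic joining the endpoints. The projections occur in order, and one interpolates between them. Set
$$D_1=3D+1,\qquad E=2R(D_1)+4,\qquad K=D+4,\qquad C_0=4K+292.$$

Let $S$ be a connected relative admissible surface for $g$ of degree $N>0$, and let $\rho\colon\pi_1S\to G$ be the induced map. Since $g$ has infinite order, $S$ is not a disk. Give a $g$-circle of exponent $m$ the length $mL$. We define a $\rho$-equivariant map $\Phi\colon\partial\widetilde S\to X$ on the boundary of the universal cover.

Choose one line over each $g$-circle. The positive generator of its stabilizer maps to some $ug^mu^{-1}$. On this line put $\Phi=u\gamma\circ p$, where $p$ is an orientation-preserving isometry to $\R$. On one line over each extra circle, let $\Phi$ send one period to a geodesic of length at most $1$. This is possible by the assumption on $\Hc$. Extend equivariantly.

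Every line over a $g$-circle now has a \emph{chart} $(p,u)$ with $\Phi=u\gamma\circ p$. The other charts we allow on it are $(p-jL,ug^j)$ for $j\in\Z$. The \emph{position} $p\bmod L$ is well defined on the $g$-circles of $S$.

The \emph{size} of a proper arc in $S$ is the distance between the $\Phi$-images of the endpoints of a lift. A \emph{band} is an embedded rectangle that meets $\partial S$ in two opposite sides, both on $g$-circles, and whose other two sides have size at most $2$. We call the latter its \emph{ends}. The \emph{length} $b$ of a band is the total length of its two sides in $\partial S$.

Lift a band to $\widetilde S$ and choose an end. As $S$ is oriented, the boundary enters the band at one endpoint of this end and leaves it at the other. Let these points have coordinates $t$ and $s$ in charts $(p,u)$ and $(p',u')$ respectively. By (b) there are continuous nondecreasing functions $a,a'\ge0$ on $[0,b]$ with $a(\theta)+a'(\theta)=\theta$ and
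$$d\big(u\gamma(t+a(\theta)),\,u'\gamma(s-a'(\theta))\big)\le D.$$
Suppose that $\theta,\theta+2r\in[0,b]$ and $|2r|\le L$. By \eqref{eq:local}, the increments of $a$ and $a'$ between these two times differ by at most $2D+1$. Their sum is $2r$, so each is within $D+1/2$ of $r$. Hence
\begin{equation}\label{eq:sync}
d\big(u\gamma(t+a(\theta)+r),\,u'\gamma(s-a'(\theta)-r)\big)\le D_1.
\end{equation}

The \emph{lag} of the chosen end is the number $\lambda\in[-E,L-E)$ with $\lambda\equiv t-s \pmod L$.

\begin{lemma}\label{lem:band}
A band of length $b$ whose ends have lags $\lambda,\lambda'$ satisfies $b+\lambda+\lambda'\le L$.
\end{lemma}
\begin{proof}
Following the two sides of the band gives $\lambda'\equiv-(\lambda+b)\pmod L$. So if the claim fails, then $b+\lambda+\lambda'\ge2L$. In that case $\theta=L-\lambda$ satisfies $\theta>E$ and $b-\theta\ge L-\lambda'>E$.

Choose charts with $t-s=\lambda$ and put $t_0=t+a(\theta)$. Then $s-a'(\theta)=t_0-L$. By \eqref{eq:sync}, the element $h=u^{-1}u'g^{-1}$ satisfies
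$$d(\gamma(t_0+r),h\gamma(t_0-r))\le D_1\qquad\text{for }|r|\le E/2.$$
By \eqref{eq:local}, the points $x=\gamma(t_0)$, $y=\gamma(t_0-E/2)$, $z=\gamma(t_0+E/2)$ and the elements $h,h^{-1}$ form a $D_1$-pinwheel of order $2$. Its radius is at least $E/2-1>R(D_1)$, a contradiction.
\end{proof}

This proof takes place in $\widetilde S$. It therefore applies to any such rectangle in $\widetilde S$, whether or not the rectangle embeds in $S$.

A finite family of disjoint bands cuts $S$ into \emph{pieces}. For a piece $\Sigma$, let $k(\Sigma)$ be the number of band ends on its boundary, and let $\ell(\Sigma)$ be the length of its intersection with the $g$-circles. The segments of $\partial\Sigma$ between consecutive ends are its \emph{corners}. Put $\kappa(\Sigma)=k(\Sigma)-2\chi(\Sigma)$. Each band has two ends and lowers the Euler characteristic by one, so
\begin{equation}\label{eq:chi}
-2\chi(S)=\sum_\Sigma\kappa(\Sigma).
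\end{equation}

\begin{prop}\label{prop:normal}
There is a family of disjoint bands for which every piece satisfies $\kappa\ge1$ and $\ell\le10C_0\kappa$.
\end{prop}
\begin{proof}
Choose a family for which the sum of $b-K$ over all bands is within $1$ of its supremum. We may discard the bands with $b<K$. No further disjoint band has length greater than $K+1$. We first show that every piece $\Sigma$ satisfies
\begin{equation}\label{eq:piece}
\ell\le C_0(3\kappa+7).
\end{equation}

Extend $\Phi$ equivariantly over the lifts of the band ends by geodesics. Then proper arcs in $\Sigma$ have a size. Choose $1-\chi(\Sigma)$ disjoint proper arcs that cut $\Sigma$ into a disk $\Delta$, with total size within $1$ of the infimum over all such systems. Lift $\Delta$ to $\widetilde S$. Map the copies of the cutting arcs to geodesics, and the rest of $\partial\Delta$ by $\Phi$.

This gives a geodesic polygon. Its vertices are of four kinds: $2k$ endpoints of band ends, at most $2-\chi$ points from extra circles, at most $\ell/L+k$ points of position $0$, and $4-4\chi$ endpoints of copies of cutting arcs. Hence it has $q\le\ell/L+3\kappa+7$ sides.

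Apply Lemma \ref{lem:polygon}. Consider a strip $(I,J)$ with $I$ on a $g$-circle. There are three cases.
\begin{enumerate}
\item $J$ lies on a band end or an extra circle. Then $|I|\le2$.
\item $J$ lies on a $g$-circle. Shrink the strip slightly and join its matched endpoints by disjoint chords of $\Delta$. This gives a band disjoint from the family, so $|I|+|J|\le K+1$.
\item $J$ lies on a copy of a cutting arc $\alpha$. Join the midpoints of $I$ and $J$ by a chord. It divides $\Delta$ into disks $\Delta_1,\Delta_2$, and divides this copy of $\alpha$ into subarcs $\alpha_i\subset\partial\Delta_i$. Number them so that the other copy of $\alpha$ lies in $\partial\Delta_2$. Regluing along $\alpha_1$ joins $\Delta_1$ to $\Delta_2$ and gives a disk. So we may replace $\alpha$ by the union of $\alpha_2$ and the chord. This lowers the total size by at least $|I|/2-2$. Hence $|I|\le6$.
\end{enumerate}
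Each strip thus covers length at most $K+1$ on the $g$-circles. Therefore
$$\ell\le144q+2q(K+1)=C_0q/2.$$
For $L\ge C_0$ this implies \eqref{eq:piece}.

It remains to exclude pieces with $\kappa\le0$. Such a piece is an annulus with $k=0$ or a disk with $k\le2$. If $k=0$ then $\Sigma=S$, and \eqref{eq:piece} gives $L\le7C_0$, which is false for large $L$.

If $\Sigma$ is a disk with $k=1$, then both sides of a lift of the adjacent band lie on the same line. The endpoints of its far end are at least $b\ge K>D$ apart along that line. This contradicts (a).

Suppose $\Sigma$ is a disk with $k=2$. If its ends belong to different bands, then these two bands and $\Sigma$ form a single band. This raises our sum by at least $K>1$, which is impossible. If its ends belong to the same band, then $S$ is an annulus. The lifts of one end then bound arbitrarily long rectangles in $\widetilde S$, contrary to Lemma \ref{lem:band}.
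\end{proof}

\subsection{Lower bounds from winding numbers}
Consider any family of disjoint bands. A corner starts where $\partial S$ leaves a band and stops where it enters one. Also, a whole $g$-circle has length divisible by $L$. So the sum of the lags on a piece $\Sigma$ is congruent to $\ell(\Sigma)$ modulo $L$. The \emph{winding number} of $\Sigma$ is the integer
$$w(\Sigma)=\frac1L\Big(\sum_{\text{ends on }\Sigma}\lambda-\ell(\Sigma)\Big).$$
The total length $NL$ of the $g$-circles is the sum of all the $\ell(\Sigma)$ and all the band lengths. Hence Lemma \ref{lem:band} gives
\begin{equation}\label{eq:degree}
N\le\sum_\Sigma\Big(\frac{k(\Sigma)}2-w(\Sigma)\Big).
\end{equation}

Call a piece \emph{bad} if it is a disk with $3\le k<n$ and $w=0$. Put
$$\Psi(\ell)=2R(4\ell+4nE+D_1)+4.$$

\begin{lemma}\label{lem:bad}
If $\Sigma$ is bad and $\Psi(\ell(\Sigma))\le L$, then some band adjacent to $\Sigma$ has length less than $\Psi(\ell(\Sigma))$.
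\end{lemma}
\begin{proof}
Lift $\Sigma$ to $\widetilde S$ and index its corners by $i\in\Z/k$ in cyclic order. Let corner $i$ run from $s_i$ to $t_i$ in a chart $(p_i,u_i)$, and let $\lambda_i$ be the lag of the end that follows it. Choose the charts one after another so that $t_i-s_{i+1}=\lambda_i$ for $0\le i\le k-2$. Since $w=0$, we have $\sum\lambda_i=\ell=\sum(t_i-s_i)$. So the same equation holds for $i=k-1$.

As $\lambda_i\ge-E$, we have $\sum|\lambda_i|\le\ell+2nE$. Hence every $s_i$ and $t_i$ is within $2\ell+2nE$ of $s_0$. The elements $h_i=u_i^{-1}u_{i+1}$ satisfy $h_0\cdots h_{k-1}=1$.

Put $\eps=4\ell+4nE+D_1$ and $r_0=R(\eps)+2$. Suppose that all adjacent bands have length at least $2r_0=\Psi(\ell)$. Then \eqref{eq:sync} with $\theta=0$ gives
$$d(\gamma(t_i+r),h_i\gamma(s_{i+1}-r))\le D_1\qquad\text{for }0\le r\le r_0.$$
So the $h_i$ and the points $x=\gamma(s_0)$, $y=\gamma(s_0-r_0)$, $z=\gamma(s_0+r_0)$ form an $\eps$-pinwheel of order $k<n$. By \eqref{eq:local} its radius exceeds $R(\eps)$, a contradiction.
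\end{proof}

\subsection{The uniform lower bound}\label{sec:bound}

\begin{thm}\label{thm:main}
There is $L_0=L_0(n,\delta,R)$ such that $\scl_{(G,\Hc)}(g)\ge1/2-1/n$ whenever $|g|\ge L_0$.
\end{thm}
\begin{proof}
It suffices to prove $-\chi(S)\ge(1-2/n)N$ for connected $S$ as above. Define constants by $A_1=10C_0n$ and $A_{j+1}=2A_j+\Psi(A_j)$, and put $C=10C_0+2\Psi(A_n)+3E$. Assume $L\ge2nC$.

Start with the family from Proposition \ref{prop:normal}. While there is a bad piece, remove from the family an adjacent band given by Lemma \ref{lem:bad}. If that band joins two different pieces, they merge and their values of $\kappa$ add. Otherwise $\kappa$ is unchanged and the new piece is not a disk. In particular $\kappa\ge1$ always holds, so disk pieces have $k\ge3$.

We claim that at every stage a disk piece with $\kappa=j\le n$ has $\ell\le A_j$. This holds at the start. A new disk is the union of two disks with $\kappa\le j-1$ and a band of length at most $\Psi(A_{j-1})$, so the claim persists. A bad piece has $\kappa\le n-3$. Hence Lemma \ref{lem:bad} applies at each step, and every removed band has length at most $\Psi(A_n)$.

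The process stops with no bad pieces. At every stage each piece satisfies $k=\kappa+2\chi\le3\kappa$. So a final piece contains at most $3\kappa/2$ removed bands, and it satisfies $\ell+kE\le C\kappa$. Therefore
\begin{equation}\label{eq:w}
w\ge-\frac{C\kappa}L\ge-\frac{\kappa}{2n}.
\end{equation}

We now show that every final piece satisfies
\begin{equation}\label{eq:each}
\Big(1-\frac2n\Big)\Big(\frac k2-w\Big)\le\frac\kappa2=\frac k2-\chi.
\end{equation}
This is clear if $w\ge\chi$. If $w\le-1$, then $\chi\le1\le|w|$, and \eqref{eq:w} gives
$$\frac k2-w=\frac\kappa2+\chi+|w|\le\frac\kappa2+2|w|\le\Big(1+\frac2n\Big)\frac\kappa2,$$
which implies \eqref{eq:each}. The only other case is $w=0$ and $\chi=1$. Then $k\ge n$ because the piece is not bad, and the left side of \eqref{eq:each} is $k/2-k/n\le k/2-1$.

Sum \eqref{eq:each} over all pieces. By \eqref{eq:chi} and \eqref{eq:degree} we obtain $(1-2/n)N\le-\chi(S)$.
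\end{proof}

\subsection{The coarse $n$-RTF condition}
We begin with trees. The proof is a version of Klyachko's car-crash argument \cite{Kly}.

\begin{lemma}\label{lem:tree}
Let $G$ act on an $\R$-tree. Suppose that the stabilizer of each direction at each point is $n$-RTF in the stabilizer of that point. Then the action is coarsely $n$-RTF with gauge $R(\eps)=6\eps$.
\end{lemma}
\begin{proof}
Suppose there is an $\eps$-pinwheel of order $k<n$ and radius greater than $6\eps$. Let $x'$ be the center of the tripod spanned by $x,y,z$. Parametrize $[y,z]$ by $\sigma$ with $\sigma(0)=x'$. Then $d(h_ix',x')\le3\eps$ and $d(x',y)>5\eps$. Since
$$[h_ix',h_iy]\subset[h_ix',x']\cup[x',z]\cup[z,h_iy],$$
we have $h_i\sigma(-4\eps)=\sigma(T_i)$ for some $T_i\ge\eps$. Put $u_i=h_1\cdots h_i$. For $0\le i<k$, let car $i$ be at $u_i\sigma(t)$ at time $t\in[-4\eps,T_{i+1}]$. Each car stops at the starting point of the next, cyclically.

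The routes form a finite tree. Subdivide it so that the routes are unions of edges and, on each open edge, a single car is the first to visit every point. Orient each edge in the direction of that car. Some vertex $v$ has all its edges pointing inward. No car starts at $v$, since its first edge would point outward. Hence no car stops at $v$ either.

Let $\tau$ be the first time that a car is at $v$. Suppose a car leaves $v$ at time $\tau$ along some edge. The first car on that edge moves toward $v$ and arrives no later than $\tau$, hence exactly at $\tau$. Repeating this, we find a cyclic sequence of distinct cars $i_1,\dots,i_j$ at $v$ at time $\tau$, each leaving along the edge by which the next one enters.

Let $e^-$ and $e^+$ be the backward and forward directions of $\sigma$ at $\sigma(\tau)$. The $j\le k$ elements $u_{i_m}^{-1}u_{i_{m+1}}$, with $m\in\Z/j$, fix $\sigma(\tau)$ and send $e^-$ to $e^+$. So they lie in one nontrivial left coset of the stabilizer of $e^-$. Their product is $1$, contrary to the hypothesis.
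\end{proof}

\begin{cor}\label{cor:tree}
Under the hypothesis of Lemma \ref{lem:tree}, with $3\le n\le\infty$, every hyperbolic element has scl at least $1/2-1/n$, even relative to the point stabilizers.
\end{cor}
\begin{proof}
Let $n$ be finite. After any rescaling, the tree is $1$-hyperbolic and the gauge is still $6\eps$. Rescale so that $|g|\ge L_0$ and apply Theorem \ref{thm:main}. For $n=\infty$, take the limit.
\end{proof}

For a simplicial tree without inversions, this is the bound of Chen--Heuer.

An action is \emph{acylindrical} if for each $\eps$ there are $A,B$ such that, for any two points at distance at least $A$, at most $B$ elements move both by at most $\eps$.

\begin{lemma}\label{lem:acyl}
An acylindrical action of a group without involutions on a geodesic hyperbolic space is coarsely $3$-RTF.
\end{lemma}
\begin{proof}
Assume $\delta=1$ and take the constants $A,B$ for displacement $4$. In an $\eps$-pinwheel of order $2$, the element $h=h_1$ swaps $y$ and $z$ up to error $\eps$. Put $\omega=(4B+1)\eps$. Let $\sigma\colon[0,l]\to X$ be a geodesic from $y$ to $z$, and suppose that $l>A+6\omega$.

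Each odd power $f=h^m$ with $1\le m\le4B+1$ swaps $y$ and $z$ up to error $\omega$. So $f\ne1$. By Lemma \ref{lem:quad} there is $c$ such that $f$ swaps $\sigma(t)$ and $\sigma(l-c-t)$ up to error $2$, for all $t\in[3\omega,l-3\omega]$. Thus $f^2$ moves these points by at most $4$.

It follows that two of the elements $h^{4j+2}$ with $0\le j\le B$ coincide. Then $h$ has order at most $4B$. This order is even, so $G$ has an involution. Hence $l\le A+6\omega$, and the radius is at most $l+2\eps$.
\end{proof}

\begin{lemma}\label{lem:proper}
Let $G$ act properly on a proper geodesic hyperbolic space $X$, with all stabilizers of points of $\partial X$ being $n$-RTF. Then the $\eps$-pinwheels of order less than $n$ with center in a given compact set have bounded radius.
\end{lemma}
\begin{proof}
Suppose the radii tend to infinity along a sequence. By properness we may assume that $k$ and $h_1,\dots,h_k$ are constant, and that $y\to\xi$ and $z\to\eta$ in $\partial X$. The bound on $(y|z)_x$ gives $\xi\ne\eta$, and $h_i\xi=\eta$ for all $i$. So the $h_i$ lie in one nontrivial left coset of the stabilizer of $\xi$ and have product $1$. This is a contradiction.
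\end{proof}

\section{Spectral gap of hyperbolic groups}\label{sec:hyp}

\subsection{The first accumulation point}\label{sec:first}

\begin{proof}[Proof of Theorem \ref{B}]
Let $3\le n\le n(G)$ be finite. By Lemma \ref{lem:proper}, the action on a Cayley graph is coarsely $n$-RTF. Only finitely many conjugacy classes have $|g|<L_0$. So by Theorem \ref{A}, only finitely many have $\scl<1/2-1/n$. For $n(G)=2$ the corresponding statement is trivial.

For the converse, write $c^\pm$ for the attracting and repelling fixed points of an element $c$ of infinite order. They have the same stabilizer. If $ac^+\ne c^+$, then also $ac^-\ne c^-$, and the commutators
$$g_m=[a,c^m]=(aca^{-1})^mc^{-m}$$
have translation length tending to infinity. Indeed, the broken path labelled by the powers of $g_m$ has segments of growing length and bounded Gromov products at its corners. So the $g_m$ represent infinitely many conjugacy classes. Commutators have $\scl\le1/2$, which settles the case $n(G)=\infty$.

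Now let $k=n(G)<\infty$. Choose $\xi\in\partial G$ and a relation $af_1\cdots af_k=1$ with $f_i\xi=\xi$ and $a\xi\ne\xi$. Let $x_0,x_1,\ldots\in G$ be a geodesic ray to $\xi$. The elements $x_j^{-1}f_ix_j$ have bounded length, so along a subsequence they do not depend on $j$. For $j,j_0$ in this subsequence, $x_jx_{j_0}^{-1}$ lies in the centralizer $Z$ of $\{f_1,\dots,f_k\}$. Hence $\xi$ lies in the limit set of $Z$.

Centralizers of finite sets are quasiconvex \cite[III.$\Gamma$.4.13--4.14]{BH}. So the attracting fixed points of infinite-order elements of $Z$ are dense in this limit set. Choose $c\in Z$ with $c^+$ so close to $\xi$ that $ac^+\ne c^+$. Apply Lemma \ref{lem:gt} with $u_i=af_i$ and $v_i=c^mu_ic^{-m}$. We have $u_iv_i^{-1}=g_m$, and both products are trivial. Hence $\scl(g_m)\le1/2-1/k$ for all $m$. By the first paragraph, equality holds for infinitely many classes.

If $n(G)=2$, then some element swaps two boundary points. The only periodic points in $\partial G$ of an infinite-order element are its fixed points, so this element has finite even order. Thus $n(G)\ge3$ if $G$ is torsion-free. Example \ref{ex:3} shows that equality occurs.
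\end{proof}

\begin{exmp}\label{ex:3}
The following automorphism is of the type studied in \cite{GS}. On the free group $F_3=\langle x,y,z\rangle$, let $\varphi$ send $x\mapsto y\mapsto z\mapsto(xy)^{-1}$. Let $G=F_3\rtimes_\varphi\langle t\rangle$, a torsion-free group. The relation $x\,\varphi(x)\,\varphi^3(x)=1$ reads
$$xt\cdot xt^2\cdot xt^{-3}=1,$$
and $x$ does not commute with $t$. So $n(G)=3$, once we know that $G$ is hyperbolic.

On $H_1(F_3;\mathbb Q)$ the characteristic polynomial of $\varphi$ is $X^3+X+1$. No root of it is a root of unity, so no positive power of $\varphi$ has a rational eigenvalue there. Since the rank is $3$, no such power preserves a proper nonzero subspace. Hence all positive powers of $\varphi$ are irreducible.

Suppose $\varphi$ had a nontrivial periodic conjugacy class. By Bestvina--Handel \cite[Theorem 4.1]{BHa}, a power of $\varphi$ would be induced by a homeomorphism of a compact surface with one boundary circle. This surface is nonorientable because the rank is odd. Its boundary is then nonzero in rational homology and gives an eigenvalue $\pm1$, a contradiction. So $\varphi$ has no periodic class, and $G$ is hyperbolic by Brinkmann's theorem \cite{Bri}.
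\end{exmp}

\subsection{The case $n=\infty$}\label{sec:infty}

\begin{proof}[Proof of Theorem \ref{C}]
Let $F$ be free on $a,c,e$. Put $a_j=c^jac^{-j}$ and $e_j=c^jec^{-j}$. These elements form a basis of the kernel $F_0$ of the exponent sum of $c$. Define
$$x=c^{-1},\quad y=aca^{-1},\quad z=ae^{-1},\qquad U_1=a_0a_1,\quad U_2=a_{10}a_{12},\quad U_3=a_{20}a_{23}.$$
Let $V_i$ be the same words in the $e_j$. Set $H=\langle x,y,z\rangle$, $A=\langle U_1,U_2,U_3\rangle$ and $B=\langle V_1,V_2,V_3\rangle$.

The $U_i$ and $V_i$ are part of a basis of $F_0$. Similarly, $x,y,z$ are part of a basis of the kernel of the exponent sum of $a$ with respect to the basis $a,c,z$. By Subsection \ref{sec:rtf}, the subgroups $H,A,B$ are $\infty$-RTF in $F$, and each is free of rank $3$. Let $G$ be the HNN extension of $F$ with two stable letters $s,t$ and relations
$$s\,(y^{-1},x^{-1},z^{-1})\,s^{-1}=(U_1,U_2,U_3),\qquad t\,(x,y,z)\,t^{-1}=(V_1,V_2,V_3).$$
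This group is torsion-free.

\emph{Step 1: $G$ is hyperbolic.} We first show that $A$ is malnormal in $F$. It is malnormal in $F_0$, being a free factor. Consider a nontrivial cyclic word of $A$ in the letters $a_j$. Up to inversion it contains some $U_i$. Its positive two-letter subwords are the $U_i$, with index differences $1,2,3$, and junctions $a_qa_p$ with $q\in\{1,12,23\}$ and $p\in\{0,10,20\}$. At a junction $p-q\notin\{1,2,3\}$. So no nonzero shift of indices takes this word to a cyclic word of $A$. This proves malnormality, and the same holds for $B$.

Conjugates of $A$ and $B$ meet trivially, since they use different letters of $F_0$. In a cyclic word of $H$ in $a,c,e$, the letters other than $c^{\pm1}$ alternate in sign. This fails for nontrivial cyclic words of $A$ and $B$. So conjugates of $H$ meet $A$ and $B$ trivially.

Each edge of the Bass--Serre tree has one endpoint at which its stabilizer is of type $A$ or $B$. A nontrivial element fixing the edge fixes no other edge at that endpoint. So fixed sets of nontrivial elements have diameter at most $2$. An acylindrical finite graph of finitely generated free groups has hyperbolic fundamental group \cite{BF,Kap}. Hence $G$ is hyperbolic.

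\emph{Step 2: $n(G)=\infty$.} Suppose that non-commuting elements $\alpha,\beta\in G$ satisfy $h_1\cdots h_k=1$ with $h_i=\alpha\beta^{j_i}$. If $\beta$ fixes a vertex, then so does $\alpha$, because vertex groups are $\infty$-RTF in $G$. Then $\alpha,\beta$ lie in a free group and freely generate a subgroup of it. This is a contradiction.

Otherwise $\beta$ has an axis, with attracting end $\zeta$. We have $\alpha\zeta\ne\zeta$, for otherwise $[\alpha,\beta]$ would fix a ray and so be trivial. Fix a center, and let a point $v$ tend to $\zeta$ along the axis. The $h_i$ and the points $v,\alpha v$ form $\eps$-pinwheels with fixed $\eps$ and unbounded radius. This contradicts Lemma \ref{lem:tree}.

\emph{Step 3: infinitely many classes have $\scl<1/2$.} For $m\ge1$ put
$$g_m=x^my^mz=c^{-m}ac^me^{-1},\qquad U=U_1^mU_2^mU_3,\qquad V=V_1^mV_2^mV_3.$$
In $G$, the element $U$ is conjugate to $g_m^{-1}$ and $V$ is conjugate to $g_m$. Moreover, $U$ is a positive word of length $4m+2$ in the $a_j$, and $V$ is the same word in the $e_j$. Since $(c^{-m}a_jc^m)e_j^{-1}=c^jg_mc^{-j}$, Lemma \ref{lem:gt} shows that $(c^{-m}Uc^m)V^{-1}$ is a product of $4m+2$ conjugates of $g_m$. It is also a product of two conjugates of $g_m^{-1}$. Hence
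$$\scl_G(g_m)\le\frac12-\frac1{4m+4}.$$

Finally, $g_m\in H$ fixes at least two edges at the vertex stabilized by $F$. So that vertex is the center of its fixed set. Any element conjugating $g_m$ to $g_{m'}$ therefore lies in $F$, and this forces $m=m'$.
\end{proof}

\section{Spectral gap of hyperbolic $3$-manifolds}\label{sec:3mfd}

\subsection{The $5$-RTF condition}

\begin{prop}\label{prop:5}
Let $\Gamma<\PSL_2(\C)$ be discrete and torsion-free. Then the stabilizer $H$ of any point of $\partial\mathbb H^3$ is $5$-RTF in $\Gamma$.
\end{prop}
\begin{proof}
We may assume that $H$ contains some $f\ne1$. In $\Gamma$, nontrivial elements with a common fixed point have the same fixed points and commute, and no element swaps two points of $\partial\mathbb H^3$. So if $a\notin H$, then $f$ and $afa^{-1}$ have no common fixed point, and $H\cap aHa^{-1}=1$.

The adjoint action of $\Gamma$ on $\mathfrak{sl}_2(\C)\cong\C^3$ preserves the form $\langle v,v'\rangle=\mathrm{tr}(vv')$ and a determinant. Let $v$ be the traceless part of a matrix for $f$. Its stabilizer is $H$. The matrices $v$ and $a\cdot v$ have no common eigenvector, so they span a nondegenerate plane. A vector is determined by its inner products with a basis of such a plane and its determinant with that basis.

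Suppose that $af_1\cdots af_k=1$ with $f_i\in H$ and $2\le k\le4$. Put $u_i=af_1\cdots af_i$ and $v_i=u_i\cdot v$, for $i\in\Z/k$. Then $u_i$ carries $(v_0,v_1)$ to $(v_i,v_{i+1})$. In particular $\langle v_i,v_i\rangle$ and $\langle v_i,v_{i+1}\rangle$ do not depend on $i$. Only the identity fixes both $v_0$ and $v_1$. In each case we find a nontrivial element of finite order.

If $k=2$, then $u_1$ swaps $v_0$ and $v_1$, so it has order $2$.

If $k=3$, then $u_1\cdot v_2$ and $v_0$ have the same inner products and determinant with $(v_1,v_2)$. So they are equal, and $u_1$ has order $3$.

If $k=4$, then $v_0\ne v_2$ and $v_1\ne v_3$ by the case $k=2$. The nonzero vector $v_1-v_3$ is orthogonal to $v_0$, $v_2$ and $v_1+v_3$. Hence $\det(v_0,v_1+v_3,v_2)=0$, that is,
$$\det(v_0,v_1,v_2)=\det(v_2,v_3,v_0).$$
So $u_2\cdot v_2$ and $v_0$ have the same inner products and determinant with $(v_2,v_3)$, and they are equal. In the same way, using $v_0-v_2$, we get $u_2\cdot v_3=v_1$. Thus $u_2$ has order $2$.
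\end{proof}

\begin{exmp}\label{ex:5}
Let $\omega=e^{2\pi i/3}$ and $m(t)=\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$. Using $\omega^2=-1-\omega$, we compute
$$m(\omega)\,m(-\omega)\,m(-\omega)\,m(\omega)\,m(-2-\omega)
=\begin{pmatrix}0&-1\\1&2+\omega\end{pmatrix}m(-2-\omega)=-I.$$
Put $a=m(\omega)$. Then $m(t)=\left(\begin{smallmatrix}1&t-\omega\\0&1\end{smallmatrix}\right)a$, and $t-\omega\in2\Z[\omega]$ for all five values of $t$. After a cyclic permutation, the identity becomes a relation
\begin{equation}\label{eq:penta}
af_1af_2af_3af_4af_5=1
\end{equation}
in $\PSL_2(\Z[\omega])$. Here the $f_i$ are translations by elements of $2\Z[\omega]$, and $a$ does not fix $\infty$.

By \eqref{eq:penta}, the reduction of $a$ modulo $2$ has order $5$ in $\mathrm{SL}_2(\mathbb F_4)$. Let $\Gamma$ be the preimage of the subgroup it generates. This is a lattice containing $a$ and the $f_i$.

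A nontrivial torsion element of $\PSL_2(\Z[\omega])$ has trace $0$ or $\pm1$, hence order $2$ or $3$. If it lay in $\Gamma$, it would be represented by a matrix $I+2B$ with $B$ over $\Z[\omega]$. But such a matrix of determinant $1$ has trace $2-4\det B$, which is not $0$ or $\pm1$. So $\Gamma$ is torsion-free, and the peripheral subgroup of $\Gamma$ fixing $\infty$ is not $6$-RTF.
\end{exmp}

\subsection{Estimates of scl in $3$-manifolds}

\begin{proof}[Proof of Theorem \ref{D}]
Part (1) is a case of Proposition \ref{prop:5}.

For (2), we show that the action of $\pi_1M$ on $\mathbb H^3$ is coarsely $5$-RTF. Suppose there are $\eps$-pinwheels of order $k\le4$ with radii tending to infinity. By Lemma \ref{lem:proper} and Proposition \ref{prop:5}, their centers leave every compact subset of $M$. So eventually each center lies deep in a cusp, and the $h_i$ lie in the group of that cusp.

Conjugate in $\PSL_2(\C)$ so that the cusp point is $\infty$ and the center is a fixed point of $\mathbb H^3$. The $h_i$ become translations by bounded complex numbers with sum $0$. Along a subsequence these numbers converge, and $y\to\xi$, $z\to\eta$ with $\xi\ne\eta$. Each limiting translation sends $\xi$ to $\eta$. So all of them are the translation by $\eta-\xi\ne0$, and their sum is not $0$. This is a contradiction.

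Parabolic elements have translation length $0$, so Theorem \ref{thm:main} applies relative to the peripheral subgroups. Since $M$ has finitely many closed geodesics of length less than $L_0$, part (2) follows.

For (3), if $Y$ is hyperbolic we apply (2). Otherwise consider the action on the JSJ-tree. By (1) and Corollary \ref{cor:tree}, all hyperbolic elements of this action have $\scl\ge3/10$. For $g$ in a piece $M$, we have $\scl_{\pi_1Y}(g)\ge\scl_{(M,\partial M)}(g)$ by \cite[Section 3.1]{CH}. So (2) handles the non-peripheral elements of the pieces.

It remains to consider the JSJ tori $T$. On each of them, scl is given by a norm on $H_1(T;\R)$ that may take the value $\infty$ and vanishes only at $0$. This is shown in the proof of the last corollary of \cite[Section 6]{CH}. Only finitely many lattice points have norm less than $3/10$, which proves (3).

Example \ref{ex:5} shows that (1) is optimal. Now fill all cusps of $\mathbb H^3/\Gamma$ along long slopes. By the hyperbolic Dehn filling theorem \cite{Thu}, the result is a closed hyperbolic manifold, and its holonomy converges to that of $\Gamma$ as the slopes grow. The peripheral subgroup at $\infty$ maps to a cyclic group. For long slopes, the image of $a$ does not commute with this group. So \eqref{eq:penta} becomes a relation \eqref{eq:rel} with $k=5$. By Proposition \ref{prop:5} and Theorem \ref{B}, the filled manifold has $\delta_\infty=3/10$. Hence (2) and (3) are optimal.
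\end{proof}

\begin{thebibliography}{CDP90}

\bibitem[BF92]{BF} M.~Bestvina and M.~Feighn. A combination theorem for negatively curved groups. \emph{J. Differential Geom.}, 35:85--101, 1992.

\bibitem[BH92]{BHa} M.~Bestvina and M.~Handel. Train tracks and automorphisms of free groups. \emph{Ann. of Math. (2)}, 135:1--51, 1992.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[Bri00]{Bri} P.~Brinkmann. Hyperbolic automorphisms of free groups. \emph{Geom. Funct. Anal.}, 10:1071--1089, 2000.

\bibitem[Cal08]{Cal08} D.~Calegari. Length and stable length. \emph{Geom. Funct. Anal.}, 18:50--76, 2008.

\bibitem[Cal09]{Cal09} D.~Calegari. \emph{scl}. MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem[CDP90]{CDP} M.~Coornaert, T.~Delzant, and A.~Papadopoulos. \emph{G\'eom\'etrie et th\'eorie des groupes}. Lecture Notes in Math. 1441, Springer, 1990.

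\bibitem[CF10]{CF} D.~Calegari and K.~Fujiwara. Stable commutator length in word-hyperbolic groups. \emph{Groups Geom. Dyn.}, 4:59--90, 2010.

\bibitem[CFL16]{CFL} M.~Clay, M.~Forester, and J.~Louwsma. Stable commutator length in Baumslag--Solitar groups and quasimorphisms for tree actions. \emph{Trans. Amer. Math. Soc.}, 368:4751--4785, 2016.

\bibitem[CH19]{CH} L.~Chen and N.~Heuer. Spectral gap of scl in graphs of groups and $3$-manifolds. arXiv:1910.14146, revised version.

\bibitem[Che18]{Che18} L.~Chen. Spectral gap of scl in free products. \emph{Proc. Amer. Math. Soc.}, 146:3143--3151, 2018.

\bibitem[Che20]{Che20} L.~Chen. Scl in graphs of groups. \emph{Invent. Math.}, 221:329--396, 2020.

\bibitem[DH91]{DH} A.~Duncan and J.~Howie. The genus problem for one-relator products of locally indicable groups. \emph{Math. Z.}, 208:225--237, 1991.

\bibitem[GS91]{GS} S.~Gersten and J.~Stallings. Irreducible outer automorphisms of a free group. \emph{Proc. Amer. Math. Soc.}, 111:309--314, 1991.

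\bibitem[Heu19]{Heu} N.~Heuer. Gaps in SCL for amalgamated free products and RAAGs. \emph{Geom. Funct. Anal.}, 29:198--237, 2019.

\bibitem[IK18]{IK} S.~Ivanov and A.~Klyachko. Quasiperiodic and mixed commutator factorizations in free products of groups. \emph{Bull. Lond. Math. Soc.}, 50:832--844, 2018.

\bibitem[IMT19]{IMT} T.~Ito, K.~Motegi, and M.~Teragaito. Generalized torsion and decomposition of $3$-manifolds. \emph{Proc. Amer. Math. Soc.}, 147:4999--5008, 2019.

\bibitem[Kap01]{Kap} I.~Kapovich. The combination theorem and quasiconvexity. \emph{Internat. J. Algebra Comput.}, 11:185--216, 2001.

\bibitem[Kly93]{Kly} A.~Klyachko. A funny property of sphere and equations over groups. \emph{Comm. Algebra}, 21:2555--2575, 1993.

\bibitem[Ols89]{Ols89} A.~Olshanskii. Diagrams of homomorphisms of surface groups. \emph{Siberian Math. J.}, 30:961--979, 1989.

\bibitem[Ols93]{Ols93} A.~Olshanskii. On residualing homomorphisms and $G$-subgroups of hyperbolic groups. \emph{Internat. J. Algebra Comput.}, 3:365--409, 1993.

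\bibitem[Thu78]{Thu} W.~Thurston. \emph{The geometry and topology of $3$-manifolds}. Princeton lecture notes, 1978.

\end{thebibliography}

\end{document}
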